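\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^{d+1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\ind}{\mathbf 1}

\title[Semiclassical measures in every dimension]
{Semiclassical measures on compact hyperbolic manifolds\\ have full support in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact real hyperbolic manifold of any dimension, every semiclassical measure of Laplace eigenfunctions has full support. In fact it gives mass at least $1/10$ to the dense geodesics, and at least $1/2$ if the manifold is a surface. The main tools are a gap theorem of Beurling type and a weighted Fourier extension estimate.
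\end{abstract}

\maketitle

\addtocounter{section}{1}

Let $M$ be a closed connected Riemannian manifold of dimension $d+1\geq 2$ and sectional curvature $-1$. We write $\Delta\leq 0$ for its Laplacian, $\varphi_t$ for the geodesic flow on the cosphere bundle $S^*M$, and $\Op_h$ for a semiclassical quantization. Consider functions $u_j\in H^2(M)$ and numbers $h_j\to 0^+$ such that
\begin{equation}\label{e:quasi}
\|u_j\|_{L^2}=1,\qquad \|(-h_j^2\Delta-I)u_j\|_{L^2}=o\big(h_j/\log(1/h_j)\big).
\end{equation}
The main example is a sequence of eigenfunctions with eigenvalues $h_j^{-2}$. We call $\mu$ a \emph{semiclassical measure} if, for some such sequence,
$$
\langle\Op_{h_j}(a)u_j,u_j\rangle\to\int a\,d\mu\quad\text{for all }a\in C_0^\infty(T^*M).
$$
Every sequence~\eqref{e:quasi} has a subsequence with such a limit, and the limit is a $\varphi_t$-invariant probability measure on $S^*M$, see~\cite[Chapter~5]{Zw}.

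\begin{theo}\label{t:support}
Every semiclassical measure on $M$ has support equal to $S^*M$.
\end{theo}

The quantum unique ergodicity conjecture of Rudnick--Sarnak~\cite{RS} predicts that eigenfunctions can only produce the Liouville measure $\mu_L$. Lindenstrauss~\cite{Li} proved this for Hecke eigenfunctions on compact arithmetic surfaces. Without arithmetic assumptions, Anantharaman~\cite{An} and Anantharaman--Nonnenmacher~\cite{AN} obtained lower bounds on the entropy of $\mu$; in our setting it is at least $d/2$. See~\cite{No} for a recent survey.

For $d=1$, Theorem~\ref{t:support} is due to Dyatlov--Jin~\cite{DJ}, who deduced it from the fractal uncertainty principle of Bourgain--Dyatlov~\cite{BD}. Dyatlov--Jin--Nonnenmacher~\cite{DJN} extended it to surfaces of variable negative curvature. For $d\geq 2$ the closest earlier result is that of Kim--Miller~\cite{KM}, which builds on Cohen's fractal uncertainty principle~\cite{Co} and on the work of Athreya--Dyatlov--Miller~\cite{ADM} on complex hyperbolic quotients. It says that $\supp\mu$ contains $S^*\Sigma$ for some compact immersed totally geodesic submanifold $\Sigma$ of dimension at least~2. This gives full support if the only such submanifold is $M$. It does not exclude, for instance, that $\mu$ is the Liouville measure of a totally geodesic hypersurface. That measure has entropy $d-1\geq d/2$, so the entropy bound does not exclude it either.

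We prove a stronger statement, which is also new for surfaces.

\begin{theo}\label{t:dense}
Let $\mu$ be a semiclassical measure and let $\mathcal D\subset S^*M$ be the set of points whose $\varphi_t$-orbit is dense in $S^*M$. Then
$$
\mu(\mathcal D)\geq \tfrac1{10}.
$$
If $M$ has no compact immersed totally geodesic submanifold $\Sigma$ with $2\leq\dim\Sigma\leq d$, in particular if $M$ is a surface, then $\mu(\mathcal D)\geq\frac12$.
\end{theo}

Theorem~\ref{t:support} follows, because the closed invariant set $\supp\mu$ then contains a dense orbit. In other words, a definite part of the mass of $\mu$ sits on ergodic components which themselves have full support. On a surface this rules out $\mu=\frac13\mu_L+\frac23\mu_0$, where $\mu_0$ lives on a proper closed invariant set and has entropy close to~1. Such a measure has full support and almost maximal entropy. (Further work on entropy for surfaces is announced in~\cite{CD}.)

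The constant $\frac12$ is the one in the bound of Faure--Nonnenmacher~\cite{FN} for scarring of quantum cat maps on periodic orbits, where it is attained~\cite{FNB}. We do not expect $\frac1{10}$ to be optimal. The $o(\cdot)$ in~\eqref{e:quasi} cannot be replaced by $\cO(\cdot)$, as shown on surfaces by Eswarathasan--Nonnenmacher~\cite[Proposition~1.9]{EN}.

Finally, we extend the control estimate~\cite[Theorem~2]{DJ} to all dimensions.

\begin{theo}\label{t:estimate}
Let $a\in C_0^\infty(T^*M)$ be nonzero at some point of $S^*M$. There are $C,h_0>0$ such that, whenever $0<h<h_0$ and $u\in H^2(M)$,
\begin{equation}\label{e:estimate}
\|u\|_{L^2}\leq C\|\Op_h(a)u\|_{L^2}+\frac{C\log(1/h)}{h}\|(-h^2\Delta-I)u\|_{L^2}.
\end{equation}
\end{theo}

Indeed, if this failed there would be a sequence~\eqref{e:quasi} with $\Op_{h_j}(a)u_j\to0$. A semiclassical measure of a subsequence would satisfy $\int|a|^2d\mu=0$, contrary to Theorem~\ref{t:support}. The constants obtained in this way are not effective. Together with unique continuation for the low eigenvalues, \eqref{e:estimate} shows that for each nonempty open $V\subset M$ there is $c_V>0$ with $\|u\|_{L^2(V)}\geq c_V\|u\|_{L^2(M)}$ for all eigenfunctions~$u$.

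\subsection{Outline of the proof}

Let $\Omega\subsetneq S^*M$ be closed and invariant. We need an upper bound on $\mu(\Omega)$ which does not depend on $\Omega$. Put $T\approx\log(1/h)$. To each orthonormal frame $q$ we attach a function $\psi_q\in L^2(\R^d)$ by restricting a lift of $u$ to a small piece of the stable horosphere through $q$. Its variable $x$ parametrizes the stable horosphere at time $-T/2$, and the dual variable $\xi$ parametrizes the unstable horosphere at time $T/2$. On average in $q$, both $|\psi_q|^2$ and $|\widehat\psi_q|^2$ reproduce $\mu$ (Proposition~\ref{p:pair}). So if $\mu(\Omega)$ is close to~1, then $\psi_q$ and $\widehat\psi_q$ mostly live on slices of $\Omega$. We rule this out in two ways, according to whether or not the point lies in the set $\cS$ of points on unstable horocycles contained in $\Omega$.

Away from $\cS$ we let $h\to0$ first. This produces a tempered distribution which vanishes on an open set and whose Fourier transform has large gaps along every line through the origin. We show that such a distribution is zero (Proposition~\ref{p:gap}). No fractal uncertainty principle is needed, and for surfaces this is the whole proof.

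By Ratner theory, $\cS$ lies in a union of sets $S^*\Sigma$ with $\Sigma$ totally geodesic. Here the slices of $\Omega$ can contain mutually orthogonal subspaces, for which there is no uncertainty principle. For cat maps this obstruction is real: Kim~\cite{Kim} constructs semiclassical measures carried by two transversal symplectic subtori. The new observation is that on a hyperbolic manifold, the geodesics which are close to $\Sigma$ and moving away from it meet a stable horosphere in thin \emph{spherical} shells. Curvature of the shells restores an uncertainty principle, through an estimate of Carbery--Iliopoulou--Wang~\cite{CIW}. It follows that most geodesics near $\Sigma$ do not leave it at all during the time $[-T/2,T/2]$. This contradicts the ordinary uncertainty principle in a direction normal to $\Sigma$.

Several ingredients have known sources. Comparing a state with its evolution at the Ehrenfest time goes back to Bonechi--De Bi\`evre~\cite{BDB} and~\cite{FN}, and also underlies~\cite{AN}; see~\cite{Han} for a related study of horocycles at that time. Our lift of $u$ is of the kind used by Zelditch~\cite{Ze}, Wolpert~\cite{Wo}, Silberman--Venkatesh~\cite{SV}, and Nelson--Venkatesh~\cite{NV}. The role of lines and horocycles comes from~\cite{Co,KM}. For $d=1$, Proposition~\ref{p:gap} is a form of Beurling's gap theorem~\cite[Chapter~VII]{Koo}. Our proof of it adapts the usual proof of Kashiwara's watermelon theorem, see~\cite{Sj}.

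\section{Preliminaries}

We may assume that $M$ is orientable, since the conclusions of Theorem~\ref{t:dense} descend from the orientation cover. The Fourier transform is $\mathcal Ff(\xi)=\widehat f(\xi)=(2\pi)^{-d/2}\int e^{-ix\cdot\xi}f(x)\,dx$. We will use the standard formula for the norm of a sum of two orthogonal projections in the form
\begin{equation}\label{e:two}
\|\ind_Xf\|^2+\|\ind_Y\widehat f\|^2\leq\big(1+\|\ind_Y\mathcal F\ind_X\|_{L^2\to L^2}\big)\|f\|^2 .
\end{equation}

\subsection{Geodesic and horospherical flows}

Write $M=\Gamma\backslash\HH$, using the upper half-space model with boundary $\R^d\cup\{\infty\}$. Let $G$ be the group of orientation preserving isometries, $K$ the stabilizer of $o=(0,1)$, and $K_0\simeq SO(d)$ the stabilizer of the upward unit vector at $o$. The frame bundle is $FM=\Gamma\backslash G$, and $S^*M\simeq FM/K_0$. We give $FM$ the Haar probability measure $dq$ and normalize the volume of $M$ accordingly. Subsets of $S^*M$ are identified with their preimages in $FM$, and measures with their $K_0$-invariant lifts.

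Define elements of $G$ by their action on the boundary:
$$
a_t(y)=e^ty,\qquad n_x(y)=y+x,\qquad
\bar n_\xi(y)=\frac{y+|y|^2\xi}{1+2\xi\cdot y+|\xi|^2|y|^2}.
$$
The geodesic flow is $q\mapsto qa_t$. The stable and unstable horospheres through $q$ are $\{qn_x\}$ and $\{q\bar n_\xi\}$, and
\begin{equation}\label{e:comm}
n_xa_t=a_tn_{e^{-t}x},\qquad \bar n_\xi a_t=a_t\bar n_{e^t\xi}.
\end{equation}
Let $U^+_x,U^-_\xi$ be the left-invariant vector fields generating $n_{sx},\bar n_{s\xi}$. Fix a left-invariant metric on $G$ for which these have lengths $|x|,|\xi|$ and $q\mapsto qa_t$ is $e^{|t|}$-Lipschitz. The norm $\|F\|_{\Lip}$ of a function on $FM$ is the sum of $\sup|F|$ and its Lipschitz constant.

By a \emph{closed geodesic submanifold} $\Sigma$ we mean the image of a totally geodesic subspace $\widetilde\Sigma\subset\HH$, $2\leq\dim\widetilde\Sigma\leq d$, on which its stabilizer in $\Gamma$ acts cocompactly. These are the submanifolds in Theorem~\ref{t:dense}. The $\Gamma$-orbit of $\widetilde\Sigma$ is locally finite. There are at most countably many $\Sigma$, since the stabilizer is finitely generated and determines $\widetilde\Sigma$. We use two known facts.
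\begin{enumerate}
\item[(D1)] Every stable and every unstable horosphere has dense projection to $S^*M$ \cite{He,Eb}.
\item[(D2)] Let $d\geq2$, $q\in FM$, and $e\in\R^d\setminus0$. The closure in $S^*M$ of the projection of $\{q\bar n_{se}a_t: s,t\in\R\}$ is either $S^*M$ or $S^*\Sigma$ for a closed geodesic submanifold $\Sigma$. This is~\cite[Theorem~1.2]{KM}; it rests on Ratner's theorem~\cite{Ra}, see also Shah~\cite{Sh}.
\end{enumerate}

From now on we fix a nonempty closed flow-invariant set $\Omega\subsetneq S^*M$ and put
$$
\cS:=\{q\in FM:\ \text{there is a unit vector $e$ such that }q\bar n_{se}\in\Omega\text{ for all }s\in\R\}.
$$
This is a closed subset of $\Omega$. By (D1) if $d=1$ and by (D2) if $d\geq2$,
\begin{equation}\label{e:singular}
\cS\subset\bigcup_\Sigma S^*\Sigma,
\end{equation}
the union being over all closed geodesic submanifolds.

\begin{lemm}\label{l:thin}
There are $c,C>0$ such that for all $q\in FM$, $\Lambda\geq1$, and unit balls $B\subset\R^d$,
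$$
\big|\{\xi\in B:\dist(q\bar n_\xi,\Omega)\leq 2/\Lambda\}\big|\leq C\Lambda^{-c}.
$$
The same holds with $n$ in place of $\bar n$.
\end{lemm}

\begin{proof}
By (D1) and compactness there are $R_0,\delta_0>0$ such that for each $q'\in FM$ some $|\xi|\leq R_0$ satisfies $\dist(q'\bar n_\xi,\Omega)\geq\delta_0$. Apply this to $q'=q\bar n_{\xi_0}a_t$, $t\geq0$. By~\eqref{e:comm}, within distance $R_0e^{-t}$ of any $\xi_0$ there is $\xi_1$ with $\dist(q\bar n_{\xi_1},\Omega)\geq\delta_0e^{-t}$. Hence there is an integer $L_0$, depending only on $R_0,\delta_0,d$, with the following property. If a cube of side between $C/\Lambda$ and~1 is cut into $L_0^d$ equal cubes, then $\dist(q\bar n_\xi,\Omega)>2/\Lambda$ on one of them. Iterating gives the bound. For $n$, reverse time.
\end{proof}

\subsection{Representations and wave packets}\label{s:packets}

Fix a sequence~\eqref{e:quasi} with semiclassical measure $\mu$. We drop the index $j$; all limits are as $h\to0$ along the sequence. Put
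$$
\hbar:=h/2,\qquad T:=\log(1/\hbar).
$$
Applying a spectral projector and renormalizing changes $u$ by $o(1)$ in $L^2$, so we may assume that
\begin{equation}\label{e:window}
u=\sum_mc_mu^{(m)},\qquad\sum_m|c_m|^2=1,\qquad\max_m|\lambda_m-h^{-1}|=o(1/T),
\end{equation}
where the $u^{(m)}$ are normalized eigenfunctions of $-\Delta$ with distinct eigenvalues $d^2/4+\lambda_m^2$.

Let $\cR(g)f(q)=f(qg)$. For $\lambda>0$, the formula
$$
\pi_\lambda(g)w=|(g^{-1})'|^{d/2-i\lambda}\,w\circ g^{-1},
$$
where $|g'|$ is the conformal factor, defines an irreducible unitary representation of $G$ on $L^2(\R^d)$. It has the $K$-fixed unit vector $w_\lambda=C_d(1+|y|^2)^{-d/2+i\lambda}$, and Schwartz functions are smooth vectors. The functions $\langle\cR(g)u^{(m)},u^{(m)}\rangle$ and $\langle\pi_{\lambda_m}(g)w_{\lambda_m},w_{\lambda_m}\rangle$ are the same spherical function. Hence there are isometries
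$$
\iota_m:L^2(\R^d)\to L^2(FM),\qquad\iota_m\pi_{\lambda_m}(g)=\cR(g)\iota_m,\qquad\iota_mw_{\lambda_m}=u^{(m)}.
$$
Their ranges are orthogonal, as they lie in different eigenspaces of the Casimir operator. Define isometries
$$
\cI^tw:=\sum_mc_me^{it(\lambda_m-1/h)}\,\iota_m\big(\hbar^{-d/4}w(\hbar^{-1/2}\,\cdot\,)\big),\qquad\cI:=\cI^0 .
$$
By~\eqref{e:window}, $\|\cI^t-\cI\|=o(1)$ uniformly for $|t|\leq T$. With $D_tw(y):=e^{-dt/2}w(e^{-t}y)$, the definition of $\pi_\lambda$ gives
\begin{align}
\label{e:act-a}\cR(a_t)\cI^sw&=e^{it/h}\,\cI^{s+t}D_tw,\\
\label{e:act-n}\cR(n_{\sqrt\hbar x})\cI w&=\cI\big(w(\cdot-x)\big).
\end{align}
In $\pi_\lambda$ the field $U^-_\xi$ acts as $(d-2i\lambda)\,\xi\cdot y+2(\xi\cdot y)\,y\cdot\partial_y-|y|^2\xi\cdot\partial_y$. Since $2\hbar\lambda_m=1+\cO(\hbar)$, rescaling gives, for $w\in\mathscr S(\R^d)$,
\begin{equation}\label{e:act-nbar}
\big\|\sqrt\hbar\,U^-_\xi\cI w+i\,\cI\big((\xi\cdot y)w\big)\big\|\leq C\hbar|\xi|\big(\||y|w\|+\||y|^2\nabla w\|\big).
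\end{equation}
Both~\eqref{e:act-n} and~\eqref{e:act-nbar} hold with $\cI^t$ in place of $\cI$, with the same constant.

Let $H_\alpha$, $\alpha\in\mathbb N_0^d$, be the orthonormal Hermite functions, so $H_0=\pi^{-d/4}e^{-|y|^2/2}$.

\begin{lemm}\label{l:scalar}
For $t\in\R$, $w\in\mathscr S(\R^d)$, and real Lipschitz $F$,
$$
\Big|\int F|\cI^tw|^2dq-\|w\|^2\int F|\cI^tH_0|^2dq\Big|\leq C\sqrt\hbar\,\|F\|_{\Lip},
$$
where $C$ depends only on finitely many Schwartz seminorms of $w$.
\end{lemm}

\begin{proof}
Assume $\|F\|_{\Lip}\leq1$ and put $B(w,w')=\int F\,\cI^tw\,\overline{\cI^tw'}\,dq$. Integrate by parts along $\sqrt\hbar\,U^\pm$ and use~\eqref{e:act-n} and~\eqref{e:act-nbar}. This gives
$$
B(\partial_kw,w')+B(w,\partial_kw')=\cO(\sqrt\hbar),\qquad B(y_kw,w')-B(w,y_kw')=\cO(\sqrt\hbar),
$$
with constants bounded by Schwartz seminorms of $w$ and $w'$. With $A_k=(y_k+\partial_k)/\sqrt2$ we obtain $B(A_k^*w,w')=B(w,A_kw')+\cO(\sqrt\hbar)$. So if $\alpha_k\geq\max(\beta_k,1)$, then
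$$
B(H_\alpha,H_\beta)=\sqrt{\beta_k/\alpha_k}\;B(H_{\alpha-1_k},H_{\beta-1_k})+\cO\big(\sqrt\hbar\,(1+|\alpha|+|\beta|)^C\big),
$$
where the first term is absent if $\beta_k=0$. The form $B$ is Hermitian and the factors $\sqrt{\beta_k/\alpha_k}$ are at most~1. Iterating, with a fixed $k$ such that $\alpha_k\ne\beta_k$ when $\alpha\neq\beta$, we get
$$
B(H_\alpha,H_\beta)=\delta_{\alpha\beta}B(H_0,H_0)+\cO\big(\sqrt\hbar\,(1+|\alpha|+|\beta|)^{C+1}\big).
$$
Now expand $w$ in Hermite functions.
\end{proof}

Define
$$
v_s:=\cI D_sH_0,\qquad\mu_h:=|v_0|^2dq .
$$
The probability measures $\mu_h$ are $K_0$-invariant because $H_0$ is radial. The following version of a standard fact about microlocal lifts is proved in the Appendix.

\begin{prop}\label{p:lift}
The measures $\mu_h$ converge weakly to $\mu$.
\end{prop}

\subsection{Propagation up to the Ehrenfest time}

\begin{lemm}\label{l:egorov}
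For $|s|,|t|\leq T$ and real Lipschitz $F$,
$$
\Big|\int F(qa_t)|v_s(q)|^2dq-\int F\,d\mu_h\Big|\leq C\sqrt\hbar\,e^{|s-t|}\|F\|_{\Lip}+o(1)\sup|F|,
$$
where $C$ and $o(1)$ do not depend on $s,t,F$.
\end{lemm}

\begin{proof}
By~\eqref{e:act-a}, $|v_{r+r'}|=|\cR(a_r)\cI^{-r}D_{r'}H_0|$. For $|r'|\leq1$, apply Lemma~\ref{l:scalar} to $\cI^{-r}$, $w=D_{r'}H_0$, and the function $F(qa_{-r})$. This gives
$$
\Big|\int F|v_{r+r'}|^2dq-\int F|v_r|^2dq\Big|\leq C\sqrt\hbar\,e^{|r|}\|F\|_{\Lip}.
$$
Summing a geometric series, we see that $\int F|v_{s-t}|^2dq$ differs from $\int F\,d\mu_h$ by at most $C\sqrt\hbar\,e^{|s-t|}\|F\|_{\Lip}$. Finally, $\int F(qa_t)|v_s|^2dq=\int F|\cR(a_{-t})v_s|^2dq$, and by~\eqref{e:act-a} the function $e^{it/h}\cR(a_{-t})v_s=\cI^{-t}D_{s-t}H_0$ differs from $v_{s-t}$ by $o(1)$ in $L^2$.
\end{proof}

\section{Proof of Theorem~\ref{t:dense}}

We construct the functions $\psi_q$, state two key estimates, and deduce the theorem from them. The estimates are proved in~\S\ref{s:regular} and~\S\ref{s:geodesic}.

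\subsection{A Fourier pair on horospheres}

Put $\ell:=T/5$ and $L:=e^\ell=\hbar^{-1/5}$. For $q\in FM$ define
$$
\psi_q(x):=(D_\ell H_0)(x)\;v_{-\ell}(qn_{\sqrt\hbar x}),\qquad x\in\R^d.
$$
By invariance of $dq$ we have $\int\|\psi_q\|^2dq=1$. So we have two probability measures on $FM\times\R^d$,
$$
\PP_-:=|\psi_q(x)|^2dq\,dx,\qquad\PP_+:=|\widehat\psi_q(\xi)|^2dq\,d\xi .
$$
For $0\leq t\leq T/2$ consider the points of $FM$
$$
p_-^t(q,x):=qn_{\sqrt\hbar x}a_{-t},\qquad p_+^t(q,\xi):=q\bar n_{\sqrt\hbar\xi}a_t .
$$
By~\eqref{e:comm},
\begin{equation}\label{e:ends}
p_-^{T/2}=qa_{-T/2}n_x,\qquad p_+^{T/2}=qa_{T/2}\bar n_\xi .
\end{equation}

\begin{prop}\label{p:pair}
Uniformly in $0\leq t\leq T/2$ and real Lipschitz $F$,
\begin{equation}\label{e:pair}
\Big|\int F(p_\pm^t)\,d\PP_\pm-\int F\,d\mu_h\Big|\leq C\hbar^{1/5}\|F\|_{\Lip}+o(1)\sup|F| .
\end{equation}
Moreover, $\PP_-(|x|>\hbar^{-1/4})\to0$ and $\PP_+(|\xi|>\hbar^{-1/4})\to0$.
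\end{prop}

\begin{proof}
Under $\PP_-$, the variable $x$ has density $|D_\ell H_0|^2$, and $qn_{\sqrt\hbar x}$ has density $|v_{-\ell}|^2$. Since $|t-\ell|\leq T/2-\ell$, the claims for $\PP_-$ follow from Lemma~\ref{l:egorov}. The same argument gives the claims for $\PP_+$ with $\widehat\psi_q$ replaced by
$$
\phi_q(\xi):=(D_\ell H_0)(\xi)\;v_\ell(q\bar n_{\sqrt\hbar\xi}).
$$
It remains to prove that $\int\|\widehat\psi_q-\phi_q\|^2dq\to0$.

By~\eqref{e:act-n}, $\widehat\psi_q(\xi)=(\cI W_\xi)(q)$, where
\begin{align*}
W_\xi(y)&=(2\pi)^{-d/2}\int e^{-ix\cdot\xi}H_0(x/L)H_0\big(L(y-x)\big)\,dx\\
&=(2\pi)^{-d/2}L^{-d}e^{-iy\cdot\xi}\int e^{-iz\cdot\xi/L}H_0\big(y/L+z/L^2\big)H_0(z)\,dz .
\end{align*}
By Plancherel's theorem in $z$, deleting the term $z/L^2$ causes an error $\cO(L^{-2})$ in $L^2(dy\,d\xi)$. What is left is $(D_\ell H_0)(\xi)\,e^{-iy\cdot\xi}(D_\ell H_0)(y)$.

Next, differentiate $\cR(\bar n_{(1-s)\sqrt\hbar\xi})\,\cI(e^{-is\xi\cdot y}D_\ell H_0)$ in $s\in[0,1]$ and use~\eqref{e:act-nbar}. We get
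$$
\big\|\cI(e^{-i\xi\cdot y}D_\ell H_0)-\cR(\bar n_{\sqrt\hbar\xi})v_\ell\big\|\leq C\hbar\big(L|\xi|+L^2|\xi|^2\big).
$$
Altogether, the norm of $\widehat\psi_q(\xi)-\phi_q(\xi)$ in $L^2(dq\,d\xi)$ is $\cO(L^{-2}+\hbar L^4)=\cO(\hbar^{1/5})$.
\end{proof}

By Propositions~\ref{p:lift} and~\ref{p:pair}, the law of $p_\pm^t$ under $\PP_\pm$ converges weakly to $\mu$, for any choice of $t=t(h)\in[0,T/2]$. Since $\sqrt\hbar\,x\to0$ in probability, it follows also that
\begin{equation}\label{e:middle}
\|\psi_q\|^2dq\to\mu\quad\text{weakly}.
\end{equation}

\subsection{Key estimates}

Put $\vartheta:=1-\mu(\Omega)$.

\begin{prop}\label{p:regular}
We have $\mu(\Omega\setminus\cS)\leq\vartheta$.
\end{prop}

\begin{prop}\label{p:geodesic}
Let $d\geq2$ and let $\Sigma_1,\dots,\Sigma_J$ be closed geodesic submanifolds. Then $\mu(S^*\Sigma_1\cup\dots\cup S^*\Sigma_J)\leq8\vartheta$.
\end{prop}

\subsection{End of the proof of Theorem~\ref{t:dense}}

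The union in~\eqref{e:singular} is countable, so Proposition~\ref{p:geodesic} gives $\mu(\cS)\leq8\vartheta$. Adding Proposition~\ref{p:regular}, we get $1-\vartheta\leq9\vartheta$, that is $\mu(\Omega)\leq\frac9{10}$. If there are no closed geodesic submanifolds, then $\cS=\emptyset$ and Proposition~\ref{p:regular} gives $\mu(\Omega)\leq\frac12$.

Let $\mathcal U_1,\mathcal U_2,\dots$ be a base of nonempty open subsets of $S^*M$. Let $\Omega_k$ be the set of points whose orbit misses at least one of $\mathcal U_1,\dots,\mathcal U_k$. It is closed and invariant, and it is not all of $S^*M$ because the geodesic flow has a dense orbit. So the bounds above apply to each $\Omega_k$. These sets increase to $S^*M\setminus\mathcal D$, which proves the theorem.\qed

\section{Away from the trapped horocycles}\label{s:regular}

This section proves Proposition~\ref{p:regular}.

\subsection{A gap theorem in $\R^d$}

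\begin{prop}\label{p:gap}
Let $\Psi\in\mathscr S'(\R^d)$ vanish on a nonempty open set. Assume that for each unit vector $e$ there are $s\in\R$, $\delta>0$, and $R_k\to\infty$ such that $\widehat\Psi$ vanishes on all the balls $B(R_kse,R_k\delta)$. Then $\Psi=0$.
\end{prop}

\begin{proof}
Suppose that $\Psi\neq0$. Some open ball in the complement of $\supp\Psi$ has a boundary point in $\supp\Psi$. Translating $\Psi$ does not change $\supp\widehat\Psi$, so we may assume that
$$
0\in\supp\Psi,\qquad B(re,r)\cap\supp\Psi=\emptyset
$$
for some $r>0$ and some unit vector $e$. Take the corresponding $s,\delta,R_k$. For $R=R_k$ and $z\in\mathbb C^d$ define the entire function
$$
\Psi_R(z):=\Big(\frac R{2\pi}\Big)^{d/2}\int e^{-R(z-y)^2/2}\Psi(y)\,dy=(2\pi)^{-d/2}\int e^{iz\cdot\xi-|\xi|^2/2R}\,\widehat\Psi(\xi)\,d\xi,
$$
where $z^2=\sum z_j^2$ and the integrals are distributional pairings. On $\R^d$ we have $\Psi_R\to\Psi$ in $\mathscr S'$ as $k\to\infty$.

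In the first integral insert a cutoff to the $1/R$-neighborhood of $\supp\Psi$. In the second insert a cutoff to the $1$-neighborhood of $\supp\widehat\Psi$. Both distributions are tempered, so for $x+i\eta$ in any fixed compact set we obtain
\begin{align}
\label{e:gap1}|\Psi_R(x+i\eta)|&\leq CR^C\exp\tfrac R2\big(|\eta|^2-\dist(x,\supp\Psi)^2\big),\\
\label{e:gap2}|\Psi_R(x+i\eta)|&\leq CR^C\exp\tfrac R2\big(|\eta|^2-\dist(-\eta,R^{-1}\supp\widehat\Psi)^2\big).
\end{align}

Let $\varepsilon>0$ and $\sigma_0\in(0,r/2)$ be small. For $x\in\R^d$ with $|x|\leq\varepsilon$, consider the subharmonic function
$$
f(\zeta):=R^{-1}\log|\Psi_R(x+\zeta e)|+\tfrac12\operatorname{Re}\zeta^2,\qquad\zeta=\sigma+i\tau,
$$
on the rectangle $-\sigma_0\leq\sigma\leq r-\sigma_0$, $|\tau|\leq|s|+\delta+1$. For $0\leq\sigma\leq r$ we have $\dist(x+\sigma e,\supp\Psi)\geq\sigma-\varepsilon$. Hence~\eqref{e:gap1} gives
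$$
f\leq r\varepsilon+\tfrac12\sigma_0^2+o(1)\quad\text{on the whole rectangle,}
$$
where $o(1)$ refers to $k\to\infty$. On the segment $I=\{\sigma=-\sigma_0,\ |\tau+s|\leq\delta/2\}$, the bound~\eqref{e:gap2} gives
$$
f\leq\tfrac12\sigma_0^2-\tfrac18\delta^2+o(1).
$$
Up to translation, the rectangle and $I$ do not depend on $\sigma_0$, and the point $0$ lies at distance $\sigma_0$ from the left side. By Hopf's lemma, the harmonic measure of $I$ at $0$ is at least $c\sigma_0$, with $c>0$ independent of $\sigma_0$. Therefore
$$
f(0)\leq r\varepsilon+\tfrac12\sigma_0^2-\tfrac18c\sigma_0\delta^2+o(1).
$$
Choose first $\sigma_0$ and then $\varepsilon$ so that the constant on the right is negative. Then $\Psi_R\to0$ uniformly on $\{|x|\leq\varepsilon\}$. Thus $\Psi$ vanishes near $0$, a contradiction.
\end{proof}

\subsection{The limiting distributions}

For $w\in L^2(\R^d)$ define measures on $FM$ by
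$$
\mu^-_w(E):=\int\mu(En_y)|w(y)|^2dy,\qquad\mu_w^+(E):=\int\mu(E\bar n_\eta)|\widehat w(\eta)|^2d\eta .
$$
Below, $\langle\Psi,w\rangle$ is antilinear in $w$, so that $\langle\Psi,w\rangle=\langle\widehat\Psi,\widehat w\rangle$.

\begin{lemm}\label{l:limit}
There is a probability measure $\nu$ on $FM\times FM$ with first marginal $\mu^-_{H_0}$ and second marginal $\mu^+_{H_0}$, and a measurable family of nonzero tempered distributions $\Psi_{p,p'}$, defined for $\nu$-almost all $(p,p')$, such that for all $w\in\mathscr S(\R^d)$ and Borel $E\subset FM$
\begin{equation}\label{e:limit}
\int_{E\times FM}|\langle\Psi_{p,p'},w\rangle|^2d\nu\leq\mu_w^-(E),\qquad
\int_{FM\times E}|\langle\Psi_{p,p'},w\rangle|^2d\nu\leq\mu_w^+(E).
\end{equation}
\end{lemm}

\begin{proof}
For $w\in L^2(\R^d)$ put
$$
V_w(q,x,\xi):=(2\pi)^{-d/2}\int\psi_q(y)\overline{w(y-x)}e^{-iy\cdot\xi}\,dy .
$$
By Plancherel's theorem,
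$$
\int|V_w|^2d\xi=\int|\psi_q(y)|^2|w(y-x)|^2dy,\qquad
\int|V_w|^2dx=\int|\widehat\psi_q(\eta)|^2|\widehat w(\eta-\xi)|^2d\eta .
$$
In particular $\|V_w\|_{L^2}=\|w\|$. Consider the map
$$
(q,x,\xi)\mapsto(p,p'):=(qa_{-T/2}n_x,\ qa_{T/2}\bar n_\xi).
$$
Recall~\eqref{e:ends}, and that the laws of $p_\pm^{T/2}$ converge to $\mu$. The two identities above then show that for $F\in C(FM)$
\begin{equation}\label{e:marg}
\int F(p)|V_w|^2\to\int F\,d\mu_w^-,\qquad\int F(p')|V_w|^2\to\int F\,d\mu_w^+ .
\end{equation}

The pushforward of $V_w\overline{V_{H_0}}\,dq\,dx\,d\xi$ is antilinear in $w$ and has total variation at most $\|w\|$. After passing to a subsequence, it converges weakly to a complex measure $\nu_w$ for every $w\in L^2$. Put $\nu:=\nu_{H_0}$; its marginals are given by~\eqref{e:marg}. For continuous $F\geq0$ and $\Phi\in C(FM\times FM)$, the Cauchy--Schwarz inequality gives
$$
\Big|\int F(p)\,\Phi\,d\nu_w\Big|^2\leq\int F(p)|\Phi|^2d\nu\cdot\int F\,d\mu_w^- .
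$$
Taking $F=1$, we see that $\nu_w=f_w\nu$ with $\|f_w\|_{L^2(\nu)}\leq\|w\|$. For general $F$ we then get $\int F(p)|f_w|^2d\nu\leq\int F\,d\mu_w^-$. Likewise $\int F(p')|f_w|^2d\nu\leq\int F\,d\mu_w^+$. These inequalities between measures extend to Borel sets.

The sum $\sum_\alpha(1+|\alpha|)^{-d-1}|f_{H_\alpha}|^2$ is $\nu$-integrable. Hence
$$
\Psi_{p,p'}:=\sum_\alpha f_{H_\alpha}(p,p')H_\alpha
$$
converges in $\mathscr S'$ for almost all $(p,p')$. For each $w\in\mathscr S$ we have $\langle\Psi_{p,p'},w\rangle=f_w(p,p')$ almost everywhere, which gives~\eqref{e:limit}. Finally, $\Psi_{p,p'}\neq0$ because $f_{H_0}=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:regular}}

Define Borel sets
\begin{align*}
E&:=\{p:\ \dist(pa_t,\Omega)\to0\text{ as }t\to+\infty\},\\
E'&:=\{p':\ \text{as }t\to+\infty,\ \dist(p'a_{-t},\Omega)\to0\text{ and }p'a_{-t}\text{ has a limit point outside }\cS\}.
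\end{align*}
By~\eqref{e:comm}, $E$ is invariant under all $n_y$ and $E'$ under all $\bar n_\eta$. By Poincar\'e recurrence, $E$ coincides with $\Omega$, and $E'$ with $\Omega\setminus\cS$, up to $\mu$-null sets. Therefore
$$
\nu(E\times FM)=\mu(\Omega),\qquad\nu(FM\times E')=\mu(\Omega\setminus\cS).
$$
It suffices to prove that $\nu(E\times E')=0$, since then these two numbers add up to at most~1.

Let $B\subset\R^d$ be a closed ball, and let $E_B$ be the set of $p\in E$ such that $pn_y\notin\Omega$ for all $y\in B$. For $y\in B$ we have $E_Bn_y\subset E\setminus\Omega$, which is $\mu$-null. So if $w\in C_0^\infty(B)$, then $\mu_w^-(E_B)=0$, and~\eqref{e:limit} gives $\langle\Psi_{p,p'},w\rangle=0$ almost everywhere on $E_B\times FM$. Let $B$ run over balls with rational center and radius, and $w$ over a countable dense subset of $C_0^\infty(B)$. Argue in the same way with $\widehat w$ and $E'$. We find that for almost all $(p,p')\in E\times E'$
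\begin{equation}\label{e:supports}
\supp\Psi_{p,p'}\subset\{y:pn_y\in\Omega\},\qquad\supp\widehat\Psi_{p,p'}\subset\{\eta:p'\bar n_\eta\in\Omega\}.
\end{equation}

Fix such a pair. By (D1), $\Psi_{p,p'}$ vanishes on a nonempty open set. Take $t_k\to+\infty$ with $p'a_{-t_k}\to p_\infty\notin\cS$, and let $e$ be a unit vector. By the definition of $\cS$ there is $s$ with $p_\infty\bar n_{se}\notin\Omega$. As $\Omega$ is closed, there is $\delta>0$ such that for large $k$ and $|\eta-se|<\delta$
$$
p'\bar n_{e^{t_k}\eta}a_{-t_k}=p'a_{-t_k}\bar n_\eta\notin\Omega .
$$
Since $\Omega$ is invariant, \eqref{e:supports} shows that $\widehat\Psi_{p,p'}$ vanishes on $B(R_kse,R_k\delta)$ with $R_k=e^{t_k}$. Proposition~\ref{p:gap} gives $\Psi_{p,p'}=0$, which happens only on a $\nu$-null set. Thus $\nu(E\times E')=0$.\qed

\section{Totally geodesic submanifolds}\label{s:geodesic}

This section proves Proposition~\ref{p:geodesic}. We assume $d\geq2$.

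\subsection{An uncertainty principle for thin shells in $\R^d$}

We use the following consequence of the refined decoupling theorem of~\cite{GIOW}.

\begin{prop}[{\cite[Theorem~1.2]{CIW}}]\label{p:CIW}
Let $\mathcal P\subset\R^d$ be a compact patch of a strictly convex $C^2$ hypersurface with nonvanishing Gaussian curvature and surface measure $d\sigma$. For each $\varepsilon>0$ there is $C_\varepsilon$ such that for all $R\geq1$, balls $B_R$ of radius $R$, weights $\rho\geq0$, and $g\in L^2(\mathcal P)$,
$$
\int_{B_R}|\widehat{g\,d\sigma}|^2\rho\leq C_\varepsilon R^\varepsilon\sup_{\mathbf T}\Big(\int_{\mathbf T}\rho^{\frac{d+1}2}\Big)^{\frac2{d+1}}\int|g|^2d\sigma,
$$
where $\mathbf T$ ranges over tubes of dimensions $R^{1/2}\times\dots\times R^{1/2}\times R$.
\end{prop}

\begin{lemm}\label{l:shell}
Let $C_0,\Lambda\geq1$, $0<m\leq\Lambda^{-2}$, and $\mathbf n\in\R^d$ with $\frac12\leq|\mathbf n|\leq2$. Let $0\leq\rho\leq1$ satisfy $\int_B\rho\leq\delta$ for all unit balls $B$. If $f\in L^2(\R^d)$ is supported in
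\begin{equation}\label{e:shell}
\big\{x:\ |x|\leq C_0\Lambda,\ \ \big|2\mathbf n\cdot x+m|x|^2\big|\leq4m\big\},
\end{equation}
then $\int\rho|\widehat f|^2\leq C\Lambda^\varepsilon\delta^{\frac2{d+1}}\|f\|^2$ for each $\varepsilon>0$, where $C$ depends only on $\varepsilon,d,C_0$.
\end{lemm}

\begin{proof}
Rotate so that $\mathbf n\cdot x=|\mathbf n|x_d$, and write $x=(x',x_d)$. On~\eqref{e:shell} we have $|x_d|\leq Cm\Lambda^2\leq C$, and hence $\big|2|\mathbf n|x_d+m|x'|^2\big|\leq Cm$. Put $R:=\Lambda^2$ and change variables by
$$
x'=\Lambda y',\qquad x_d=-\frac{m\Lambda^2}{2|\mathbf n|}\,y_d .
$$
Make the dual change from $\xi$ to $\eta$; the ratio $\int\rho|\widehat f|^2/\|f\|^2$ is unaffected. Now $f$ is supported in
\begin{equation}\label{e:parab}
\big\{|y'|\leq C,\ \ \big|y_d-|y'|^2\big|\leq C/R\big\}.
\end{equation}
A cube of side $R^{1/2}$ in $\eta$ corresponds to a box in $\xi$ with sides $1,\dots,1,2|\mathbf n|/(m\Lambda)$, all at least~1. So the average of $\rho$ over every such cube, and hence over every tube $\mathbf T$, is at most $C\delta$. Since $\rho\leq1$ and $|\mathbf T|\sim R^{(d+1)/2}$, the supremum in Proposition~\ref{p:CIW} is at most $C\delta^{2/(d+1)}R$.

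Slice~\eqref{e:parab} into the paraboloids $y_d=|y'|^2+s$, $|s|\leq C/R$. Apply the Cauchy--Schwarz inequality in $s$, which gains a factor $C/R$, and Proposition~\ref{p:CIW} on each slice. For any $f$ supported in a set of the form~\eqref{e:parab} we get
\begin{equation}\label{e:local}
\int_{B_R}\rho|\widehat f|^2\leq C_\varepsilon R^\varepsilon\delta^{\frac2{d+1}}\|f\|^2 .
\end{equation}
Cover $\R^d$ by boundedly overlapping balls $B$ of radius $R$. Choose Schwartz functions $\chi_B$ with $|\chi_B|\geq1$ on $B$, with $\mathcal F^{-1}\chi_B$ supported in $B(0,1/R)$, and with $\sum_B|\chi_B|^2\leq C$. Then $\mathcal F^{-1}(\chi_B\widehat f)$ is supported in a set of the form~\eqref{e:parab} with a larger $C$. Apply~\eqref{e:local} to it on $B$ and sum over $B$.
\end{proof}

\subsection{Geodesics leaving a submanifold}

Pass to the hyperboloid model in Minkowski space $\R^{1,d+1}$. An element $g\in G$ is a frame $(\mathbf x,\mathbf v,\mathbf e_1,\dots,\mathbf e_d)$, where $\mathbf x\in\HH$ and $\mathbf v$ is the direction of the geodesic. Put $\mathbf b_\pm=\mathbf x\pm\mathbf v$ and $\mathbf e(y)=\sum y_k\mathbf e_k$. The boundary point $g(y)$ is the null line through $\mathbf b_-+2\mathbf e(y)+|y|^2\mathbf b_+$, and $g(\infty)$ is the line through $\mathbf b_+$.

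Each lift of each $\Sigma_j$ has the form $\HH\cap W^\perp$, where $W\neq0$ is a spacelike subspace. Let $\mathcal W$ be the family of all these subspaces. For $W\in\mathcal W$, let $z_\pm(g)=z_\pm(g,W)$ and $N_g(y)$ be the orthogonal projections to $W$ of $\mathbf b_\pm$ and $\mathbf e(y)$. The geodesic of $g$ lies in the lift exactly when $z_+=z_-=0$. We have
\begin{equation}\label{e:z}
\begin{gathered}
z_\pm(ga_t)=e^{\pm t}z_\pm(g),\\
z_+(gn_x)=z_+(g),\qquad z_-(gn_x)=z_-(g)+2N_g(x)+|x|^2z_+(g),\\
z_-(g\bar n_\xi)=z_-(g),\qquad z_+(g\bar n_\xi)=z_+(g)+2N_g(\xi)+|\xi|^2z_-(g).
\end{gathered}
\end{equation}
For a unit vector $\mathbf w\in W$, expanding $\langle\mathbf w,\mathbf w\rangle=1$ in the frame gives
\begin{equation}\label{e:normal}
\langle\mathbf w,N_g(y)\rangle=\mathbf n\cdot y,\qquad|\mathbf n|^2=1+\langle\mathbf w,z_+(g)\rangle\langle\mathbf w,z_-(g)\rangle
\end{equation}
for some $\mathbf n\in\R^d$. So where $z_\pm$ are bounded, the projections of all frame vectors are bounded, and $z_\pm$ are Lipschitz in $g$, uniformly in $W$. The vector $(z_++z_-)/2$ has length $\sinh\dist(\mathbf x,\HH\cap W^\perp)$. By local finiteness and compactness of $M$, for each $C$ the number of $W\in\mathcal W$ with $|z_\pm(g,W)|\leq C$ is therefore bounded uniformly in $g$.

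Let $\Lambda$ be large and independent of $h$, and put
$$
\beta:=\tfrac12\Lambda^{-2},\qquad\alpha:=\hbar^{0.19}.
$$
Since $\mathcal W$ is $\Gamma$-invariant, we can define subsets of $FM$ by
\begin{align*}
Z^\pm&:=\{\Gamma g:\ \text{for some }W\in\mathcal W,\ \ |z_\mp|\leq|z_\pm|\text{ and }\alpha\leq|z_\pm|\leq\beta\},\\
\widetilde Z^\pm&:=\{\Gamma g:\ \text{for some }W\in\mathcal W,\ \ |z_\mp|\leq2|z_\pm|\text{ and }0<|z_\pm|\leq2\beta\}.
\end{align*}
Points of $Z^+$ are close to some $\Sigma_j$ and moving away from it, while points of $Z^-$ are approaching it. In the rest of this section, $c,C>0$ may depend on $\Omega$ and $\mathcal W$, but not on $\Lambda$ or $h$.

\begin{lemm}\label{l:norm}
For $p,p'\in FM$ let
$$
X=\{x:pn_x\in\widetilde Z^+\},\qquad Y=\{\xi:\dist(p'\bar n_\xi,\Omega)<1/\Lambda\}.
$$
Then $\|\ind_Y\mathcal F\ind_X\|_{L^2\to L^2}\leq C\Lambda^{-c}$. The same bound holds for
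$$
X=\{x:\dist(pn_x,\Omega)<1/\Lambda\},\qquad Y=\{\xi:p'\bar n_\xi\in\widetilde Z^-\}.
$$
\end{lemm}

\begin{proof}
By the symmetry of~\eqref{e:z} and of Lemma~\ref{l:thin}, and by taking adjoints, it suffices to treat the first pair. Choose a Schwartz function $\kappa\geq0$ with $\int\kappa=1$ which is positive on the closed unit ball and has $\widehat\kappa$ supported in that ball. Let $\rho$ be the convolution of $\Lambda^d\kappa(\Lambda\,\cdot\,)$ with the indicator function of the $1/\Lambda$-neighborhood of $Y$. Then
$$
c\,\ind_Y\leq\rho\leq1,\qquad\supp\widehat\rho\subset\{|x|\leq\Lambda\},\qquad\int_B\rho\leq C\Lambda^{-c}\ \text{ for unit balls }B,
$$
the last bound by Lemma~\ref{l:thin}.

Let $f$ be supported in $X$. Tile $\R^d$ by cubes $Q$ of side $\Lambda$ and put $f_Q=\ind_Qf$. The functions $\widehat{f_Q}$ and $\widehat{f_{Q'}}$ are orthogonal in $L^2(\rho\,d\xi)$ when $\dist(Q,Q')>\Lambda$. So $\int\rho|\widehat f|^2\leq C\sum_Q\int\rho|\widehat{f_Q}|^2$, and it is enough to treat one cube.

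Lift $p$ to $G$. Then $X\cap Q$ is the union over $W\in\mathcal W$ of the sets
$$
X_W=\{x\in Q:\ |z_-(pn_x,W)|\leq2m_W\},\qquad m_W:=|z_+(p,W)|,
$$
where only $W$ with $0<m_W\leq\Lambda^{-2}$ occur. Suppose that $x_0\in X_W$, and let $x_Q$ be the center of $Q$. By~\eqref{e:z} and~\eqref{e:normal} at $g=pn_{x_0}$, we have $|z_-(pn_{x_Q},W)|\leq C\Lambda$. Hence $|z_\pm(pn_{x_Q}a_{\log\Lambda},W)|\leq C$. It follows that at most $C$ of the sets $X_W$ are nonempty.

For one of them, put $m=m_W$ and $\mathbf w=z_+(g)/m$, where again $g=pn_{x_0}$. If $x_0+x\in X_W$, then by~\eqref{e:z} and~\eqref{e:normal}
$$
\big|2\mathbf n\cdot x+m|x|^2\big|=\big|\langle\mathbf w,z_-(gn_x)-z_-(g)\rangle\big|\leq4m,\qquad\big||\mathbf n|^2-1\big|\leq2m^2 .
$$
Thus $X_W$ lies in a translate of a set of the form~\eqref{e:shell}. Now apply Lemma~\ref{l:shell} with $\delta=C\Lambda^{-c}$ and $\varepsilon$ small.
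\end{proof}

\begin{lemm}\label{l:leave}
For all four choices of signs $\sigma,\sigma'\in\{+,-\}$, uniformly in $0\leq t\leq T/2$,
$$
\PP_\sigma\big(p_\sigma^t\in Z^{\sigma'}\big)\leq\vartheta+C\Lambda^{-c}+o(1).
$$
\end{lemm}

\begin{proof}
Apply~\eqref{e:two} to $\psi_q$ and the first pair of sets in Lemma~\ref{l:norm}, with $p=qa_{-T/2}$ and $p'=qa_{T/2}$. Integrating in $q$ and using~\eqref{e:ends}, we get
$$
\PP_-\big(p_-^{T/2}\in\widetilde Z^+\big)+\PP_+\big(\dist(p_+^{T/2},\Omega)<1/\Lambda\big)\leq1+C\Lambda^{-c}.
$$
The law of $p_+^{T/2}$ converges to $\mu$, so the second term is at least $\mu(\Omega)-o(1)$. Hence the first term is at most $\vartheta+C\Lambda^{-c}+o(1)$. The second pair of sets gives the same bound for $\PP_+(p_+^{T/2}\in\widetilde Z^-)$.

Since $z_\pm$ are Lipschitz, the $c\alpha$-neighborhood of $Z^\pm$ lies in $\widetilde Z^\pm$. So there are functions $F_\pm$ with
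$$
\ind_{Z^\pm}\leq F_\pm\leq\ind_{\widetilde Z^\pm},\qquad\|F_\pm\|_{\Lip}\leq C/\alpha .
$$
For these functions the right-hand side of~\eqref{e:pair} is $o(1)$, because $\hbar^{1/5}/\alpha\to0$. Using~\eqref{e:pair} at time $T/2$, we get $\int F_\pm\,d\mu_h\leq\vartheta+C\Lambda^{-c}+o(1)$. Using it again at time $t$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p:geodesic}}

Call $(q,x)$ \emph{good} if
$$
|x|\leq\hbar^{-1/4},\qquad p_-^0\notin Z^+\cup Z^-,\qquad p_-^{T/6}\notin Z^-,\qquad p_-^{T/3}\notin Z^- .
$$
Call $(q,\xi)$ \emph{good} if
$$
|\xi|\leq\hbar^{-1/4},\qquad p_+^0\notin Z^+\cup Z^-,\qquad p_+^{T/6}\notin Z^+,\qquad p_+^{T/3}\notin Z^+ .
$$
Let $X_q$ and $Y_q$ be the sets of good $x$ and good $\xi$. By Proposition~\ref{p:pair} and Lemma~\ref{l:leave},
\begin{equation}\label{e:bad}
\PP_-(x\notin X_q)+\PP_+(\xi\notin Y_q)\leq8\vartheta+C\Lambda^{-c}+o(1).
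\end{equation}

Let $\mathcal Q$ be the open set of all $q=\Gamma g$ such that $|z_\pm(g,W)|<\beta/2$ for some $W\in\mathcal W$. It contains each $S^*\Sigma_j$. Fix such $q,g,W$ and a unit vector $\mathbf w\in W$. Let $\mathbf n$ be given by~\eqref{e:normal}, so that $|\mathbf n|\geq\frac12$.

Let $x\in X_q$ and $g_t:=gn_{\sqrt\hbar x}a_{-t}$. For small $h$ we have $|z_\pm(g_0)|\leq\beta$. Since $p_-^0\notin Z^+\cup Z^-$, in fact $|z_\pm(g_0)|<\alpha$. By~\eqref{e:z},
$$
|z_+(g_{T/6})|<\alpha,\qquad|z_-(g_{T/6})|<\alpha\hbar^{-1/6}\leq\beta
$$
for small $h$. Since $p_-^{T/6}\notin Z^-$, it follows that $|z_-(g_{T/6})|<\alpha$. Repeating this step gives $|z_-(g_{T/3})|<\alpha$. Therefore
$$
|z_-(gn_{\sqrt\hbar x})|<\alpha\hbar^{1/3}\leq\hbar^{0.52}.
$$
In the formula~\eqref{e:z} for the left-hand side, the quadratic term has size $\hbar|x|^2|z_+(g)|\leq\alpha\hbar^{1/2}$. Pairing with $\mathbf w$, we find
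$$
X_q\subset\{x:|\mathbf n\cdot x-c_-|\leq\hbar^{0.02}\},\qquad c_-:=-\frac{\langle\mathbf w,z_-(g)\rangle}{2\sqrt\hbar}.
$$
The same argument forward in time gives
$$
Y_q\subset\{\xi:|\mathbf n\cdot\xi-c_+|\leq\hbar^{0.02}\},\qquad c_+:=-\frac{\langle\mathbf w,z_+(g)\rangle}{2\sqrt\hbar},
$$
with the \emph{same} vector $\mathbf n$.

The Hilbert--Schmidt bound for the one-dimensional Fourier transform in the direction $\mathbf n$ now gives $\|\ind_{Y_q}\mathcal F\ind_{X_q}\|\leq C\hbar^{0.02}$. By~\eqref{e:two}, for every $q\in\mathcal Q$
$$
(1-C\hbar^{0.02})\|\psi_q\|^2\leq\int_{\R^d\setminus X_q}|\psi_q|^2dx+\int_{\R^d\setminus Y_q}|\widehat\psi_q|^2d\xi .
$$
Integrate over $\mathcal Q$ and use~\eqref{e:middle} and~\eqref{e:bad}. Since $\mathcal Q$ is open,
$$
\mu(S^*\Sigma_1\cup\dots\cup S^*\Sigma_J)\leq\mu(\mathcal Q)\leq\liminf_{h\to0}\int_{\mathcal Q}\|\psi_q\|^2dq\leq8\vartheta+C\Lambda^{-c}.
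$$
Letting $\Lambda\to\infty$ proves the proposition.\qed

\appendix
\section*{Appendix: The limit of the lifted measures}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Proposition~\ref{p:lift}. Passing to a subsequence, assume that $\mu_h\to\mu'$. We show that $\mu'=\mu$ by computing one limit in two ways.

Let $\mathbb S^d\subset T_o\HH=\R^{d+1}$ be the unit sphere with its probability measure, and let $\omega_0$ be the upward vector. For $y\in\R^d$, let $\omega(y)\in\mathbb S^d$ be the velocity at $o$ of the geodesic coming from $y$. This map is a $K$-equivariant inverse stereographic projection with $\omega(0)=\omega_0$. Define an isometry $\cJ:L^2(\mathbb S^d)\to L^2(FM)$ by
$$
\cJ\phi:=\sum_mc_m\,\iota_m\big((\phi\circ\omega)\,w_{\lambda_m}\big).
$$
Then $\cJ1=u$ and $\cR(k)\cJ\phi=\cJ(\phi\circ k^{-1})$ for $k\in K$.

For $\zeta\in\R^{d+1}$, let $X_\zeta$ be the left-invariant vector field which moves a frame by parallel transport in the direction $\zeta$. On $(\phi\circ\omega)w_\lambda$ it acts through
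\begin{equation}\label{e:compact}
\phi\mapsto(i\lambda-d/2)(\zeta\cdot\omega)\phi+V_\zeta\phi,
\end{equation}
where $V_\zeta$ is a vector field on $\mathbb S^d$, linear in $\zeta$ and independent of $\lambda$. For $\zeta=\omega_0$ this follows by differentiating $\pi_\lambda(a_t)$, and in general by $K$-equivariance.

Fix a real $F\in C^\infty(FM)$ and put $Q(\phi):=\int F|\cJ\phi|^2dq$. We claim that for each polynomial $\phi$, and for both $\tilde\mu=\mu$ and $\tilde\mu=\mu'$,
\begin{equation}\label{e:claim}
\lim_{h\to0}Q(\phi)=\int_K\int_{FM}|\phi(k\omega_0)|^2F(qk^{-1})\,d\tilde\mu(q)\,dk .
\end{equation}
Letting $|\phi|^2$ concentrate at $\omega_0$ then gives $\mu=\mu'$, because both measures are $K_0$-invariant.

\smallskip\noindent\emph{The case $\tilde\mu=\mu$.}
By~\eqref{e:compact} and~\eqref{e:window}, $\cJ\phi=\phi(-ihX)u+\cO(h)_{L^2}$. Here $X$ denotes the fields $X_\zeta$ for the coordinate vectors $\zeta$, and each monomial is taken in any order. Hence $Q(\phi)=\langle Au,u\rangle+\cO(h)$, where $A$ is the semiclassical differential operator on $M$ obtained by applying $\phi(-ihX)^*F\phi(-ihX)$ and averaging over the fibers of $FM\to M$. The unit vector represented by $q$ has coordinates $k\omega_0$ in the frame $qk^{-1}$. So the principal symbol of $A$ at this vector is $\int_K|\phi(k\omega_0)|^2F(qk^{-1})\,dk$. Since $u$ is spectrally localized, the definition of $\mu$ applies to $A$ and gives~\eqref{e:claim}.

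\smallskip\noindent\emph{The case $\tilde\mu=\mu'$.}
Differentiate $\cR(\exp(-shX_\zeta))\cJ(e^{is\zeta\cdot\omega}\phi)$ in $s\in[0,1]$ and use~\eqref{e:compact}. This shows that $\cJ(e^{i\zeta\cdot\omega}\phi)$ differs from $\cR(\exp(hX_\zeta))\cJ\phi$ by $\cO(h(1+|\zeta|^2))$ in $L^2$. Therefore
\begin{equation}\label{e:mod}
Q(e^{i\zeta\cdot\omega}\phi)=Q(\phi)+\cO\big(h(1+|\zeta|^2)\big).
\end{equation}
Fix $\Lambda\geq1$. Put $\sigma:=\Lambda\sqrt\hbar$ and $\gamma(z):=(\pi\sigma^2)^{-(d+1)/4}e^{-|z|^2/2\sigma^2}$ for $z\in\R^{d+1}$. By Plancherel's theorem,
$$
\int\gamma(\omega-z)\gamma(\omega'-z)\,dz=\int e^{i\zeta\cdot(\omega-\omega')}|\widehat\gamma(\zeta)|^2d\zeta .
$$
Multiply by $\phi(\omega)\overline{\phi(\omega')}$. Both sides become kernels of the same trace class operator on $L^2(\mathbb S^d)$. Taking the trace against $\cJ^*F\cJ$ and using~\eqref{e:mod}, we get
\begin{equation}\label{e:dephase}
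\int Q\big(\gamma(\cdot-z)\phi\big)\,dz=\int Q(e^{i\zeta\cdot\omega}\phi)|\widehat\gamma(\zeta)|^2d\zeta=Q(\phi)+\cO(h+\Lambda^{-2}).
\end{equation}

The region $\big||z|-1\big|>\frac12$ contributes $o(1)$ to the left-hand side. Elsewhere write $z=(1+\sigma r)k\omega_0$, so that $dz$ is a constant times $\sigma(1+\sigma r)^d\,dr\,dk$. By $K$-equivariance,
$$
\sigma\,Q\big(\gamma(\cdot-z)\phi\big)=\int F(qk^{-1})|\cJ\phi_{r,k}|^2dq,\qquad
\phi_{r,k}(\omega):=\sigma^{1/2}\gamma\big(\omega-(1+\sigma r)\omega_0\big)\phi(k\omega).
$$
We have
$$
|\omega-(1+\sigma r)\omega_0|^2=\sigma^2r^2+(1+\sigma r)|\omega-\omega_0|^2,\qquad|\omega(y)-\omega_0|^2=\frac{4|y|^2}{1+|y|^2}.
$$
Hence $\|\phi_{r,k}\|^2\leq Ce^{-r^2}$. Moreover, for fixed $r,k$ the rescaled functions $\hbar^{d/4}\big((\phi_{r,k}\circ\omega)w_{\lambda_m}\big)(\sqrt\hbar\,y)$ converge in $L^2(\R^d)$, uniformly in $m$, to the Schwartz function
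$$
w_{r,k}(y)=C_\Lambda\,e^{-r^2/2}\,\phi(k\omega_0)\,e^{-2|y|^2/\Lambda^2+i|y|^2/2}.
$$
Thus $\cJ\phi_{r,k}=\cI w_{r,k}+o(1)$ in $L^2$, and Lemma~\ref{l:scalar} gives $|\cJ\phi_{r,k}|^2dq\to\|w_{r,k}\|^2\mu'$.

By dominated convergence, the left-hand side of~\eqref{e:dephase} tends to a constant times the right-hand side of~\eqref{e:claim} with $\tilde\mu=\mu'$. The constant does not depend on $F$ or $\phi$, and taking $F=1$, $\phi=1$ shows that it equals~1. Letting $\Lambda\to\infty$ gives~\eqref{e:claim}.\qed

\end{document}
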